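# The optimal spectral gap for congruence covers of thin hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be a geometrically finite subgroup of an arithmetic lattice in $\mathrm{SO}(n+1,1)$ defined by a quadratic form. For $n\ge5$ and every $\varepsilon>0$, we prove that the congruence covers of $\Lambda\backslash\mathbb H^{n+1}$ have boundedly many Laplace eigenvalues below $n-1-\varepsilon$. The constant $n-1$ is optimal; the best previous constant, due to Magee, is less than $2$ in every dimension. In all dimensions we obtain an explicit gap as soon as the critical exponent of $\Lambda$ exceeds the spectral exponent of the ambient lattice.

## 1. Introduction

Let $n\ge2$ and $m=n+2$, and let $F$ be a totally real field with ring of integers $\mathcal O$. Let $V=F^m$ carry a symmetric bilinear form $B$ that has signature $(n+1,1)$ at one real place $v_0$ and is definite at the others. Put $L=\mathcal O^m$ and $\mathbb H=\mathbb H^{n+1}$.

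Let $\Lambda\subset \mathrm{SO}(L)\cap \mathrm{SO}^0(n+1,1)$ be torsion-free and geometrically finite, with critical exponent $\delta>n/2$. For a nonzero ideal $\mathfrak a$, let $\Lambda(\mathfrak a)$ be the kernel of reduction modulo $\mathfrak a$. The spectrum of $\Lambda(\mathfrak a)\backslash\mathbb H$ below $n^2/4$ consists of finitely many eigenvalues, the lowest being $\delta(n-\delta)$ [LP, Su].

For $s>n/2$, let $N(s,\mathfrak a)$ count the eigenvalues $\le s(n-s)$ with multiplicity, and set
$$s_\infty(\Lambda)=\inf\Big\{s>n/2:\ \sup_{\mathfrak a}N(s,\mathfrak a)<\infty\Big\}.$$
Trivially $s_\infty(\Lambda)\le\delta$, and strict inequality gives a uniform spectral gap.

### Previous results

The best known explicit exponent is due to Magee [M, Theorem 1.6], who built on Sarnak–Xue [SX], Gamburd [G] and Kelmer–Silberman [KS]. It is
$$s_n^0=n-\frac{2(n-1)}{(n+1)(n+2)}.$$
If $\delta>s_n^0$, then after passing to a finite-index subgroup there are no new eigenvalues below $s_n^0(n-s_n^0)$ at levels coprime to a fixed ideal.

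For subgroups of $\mathrm{SL}_2(\mathbb Z)$, Gamburd obtained the exponent $5/6$ at prime levels. Calderón and Magee [CM] improved this to $\delta/6+2/3$ for Schottky groups with $\delta>4/5$. Non-explicit gaps are known more generally [BGS, Sa], and Lutsko [Lu] recently proved density estimates for exceptional eigenvalues. For congruence lattices with $n\ge3$, Bergeron and Clozel [BC] proved the optimal bound $\lambda_1\ge n-1$.

### New results

Let $\delta_{\rm alg}(\Lambda)$ be the supremum of the critical exponents of those subgroups of $\Lambda$ that are not Zariski dense in $\mathrm{SO}(V)$.

**Theorem A.** *If $n\ge5$, then*
$$s_\infty(\Lambda)\le\max\Big\{\delta_{\rm alg}(\Lambda),\ \frac{\delta+n-2}{2}\Big\}\le n-1 .$$
*If $\Lambda$ is Zariski dense, then also $s_\infty(\Lambda)\ge\delta_{\rm alg}(\Lambda)$.*

In particular, $s_\infty(\Lambda)=n-1$ whenever $\Lambda$ is Zariski dense and contains a lattice of a conjugate of $\mathrm{SO}(n,1)$. McMullen's groups in [M, §6] are of this kind, have infinite covolume, and have $\delta$ arbitrarily close to $n$. So $n-1$ is optimal even among thin groups with very large limit sets.

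**Theorem B.** *Let $n\ge2$, and let $\theta$ be the value of $s_\infty$ for a torsion-free congruence subgroup of $\mathrm{SO}(L)$. Then*
$$s_\infty(\Lambda)\le\frac{\delta+\theta}{2}.$$
*The same holds, with $n=1$, for finitely generated subgroups of $\mathrm{SL}_2(\mathbb Z)$.*

Both theorems concern all levels. They also hold in Magee's form.

**Complement.** *Let $s_*$ be the upper bound in Theorem A or B. After replacing $\Lambda$ by a fixed finite-index subgroup, the following holds for each $s>s_*$. There is an ideal $\mathfrak a_0$ such that, for all $\mathfrak a$ coprime to $\mathfrak a_0$, the manifolds $\Lambda(\mathfrak a)\backslash\mathbb H$ and $\Lambda\backslash\mathbb H$ have the same eigenvalues in $[0,s(n-s)]$, with multiplicity.*

It is known that $\theta\le39/64$ for $n=1$ [Ki], that $\theta\le n-25/32$ for $n\ge2$ [BS, BB], and that $\theta\le n-1$ for $n\ge3$ [BC]. This gives the following exponents (smaller is better).

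| $n$ | previous exponent | new exponent | gives a gap when |
|---|---|---|---|
| $1$ | $5/6$; $\ \delta/6+2/3$ (Schottky) | $\delta/2+39/128$ | $\delta>39/64$ |
| $2$ | $11/6$ | $\delta/2+39/64$ | $\delta>39/32$ |
| $3$ | $14/5$ | $\delta/2+1$ | $\delta>2$ |
| $4$ | $19/5$ | $\delta/2+3/2$ | $\delta>3$ |
| $\ge5$ | $s_n^0$ | $n-1$ (optimal) | $\delta>n-1$ |

For example, the Apollonian group has $n=2$ and $\delta=1.30568\ldots$ [Mc], far outside Magee's range. For its torsion-free, orientation-preserving subgroups of finite index, Theorem B gives $s_\infty<1.2623$.

The proofs use compactness, so $\mathfrak a_0$ is not effective. We do not claim optimality for $n\le4$.

Like [BC], and hence like [M], Theorem A relies on Arthur's endoscopic classification [A]; see [AG+, HD] for the completion of its proof. Theorem B does not. With $\theta\le n-25/32$ it already improves $s_n^0$ for every $n\ge2$.

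### Method

Infinitely many new eigenvalues would produce a positive definite function $\phi$ on the ambient lattice that decays slowly along $\Lambda$. The function $|\phi|^2$ is nonnegative, so its sum over $\Lambda$ is at most its sum over the lattice, which automorphic forms control. This proves Theorem B.

For Theorem A, we show that the eigenvalue $n-1$ of the lattice involves only "small" representations of the congruence quotients. We then split $\phi$ into two parts. One is induced from subgroups that are not Zariski dense. The tensor square of the other avoids the small representations.

Several ideas are borrowed:

- tensor powers of matrix coefficients, from [CHH];
- large dimensions of congruence representations, from [SX];
- limits of congruence permutation representations, from [BLS];
- archimedean poles forcing zeros of twisted $L$-functions, from [LRS];
- the passage from Arthur parameters to theta lifts, from [BMM];
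- the detection of small representations on unipotent subgroups, from Howe [H].

## 2. From eigenvalues to matrix coefficients

### 2.1. The ambient lattice

Write $\mathrm{sn}$ for the spinor norm. For each prime $\mathfrak p$ put
$$K_{\mathfrak p}=\{g\in \mathrm{SO}(L_{\mathfrak p}):\ \mathrm{sn}(g)=1,\ g\equiv1 \bmod 3\},\qquad K=\prod_{\mathfrak p}K_{\mathfrak p},\qquad \Gamma=\mathrm O(V)(F)\cap K .$$
Then $\Gamma$ is torsion-free. It is dense in $K$ by strong approximation for the spin group.

Moreover, $\Gamma$ contains a principal congruence subgroup of $\mathrm O(L)$. Indeed, $(\det,\mathrm{sn})$ takes finitely many values on the finitely generated group $\mathrm O(L)$. Each nontrivial value stays nontrivial at some prime, where a congruence condition excludes it.

The count $N(s,\mathfrak a)$ increases with divisibility, so replacing $\Lambda$ by $\Lambda\cap\Gamma$ does not change $s_\infty$. Nor does it change $\delta$ or $\delta_{\rm alg}$. **We assume from now on that $\Lambda\subset\Gamma$.** This is the subgroup meant in the Complement.

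For $\mathrm{SL}_2(\mathbb Z)$, let $\Gamma$ be the principal congruence subgroup of level $3$ and let $K$ be its closure in $\mathrm{SL}_2(\hat{\mathbb Z})$. Section 2 and the proof of Theorem B then apply verbatim.

### 2.2. Heat kernels

Fix $o\in\mathbb H$ and write $|\gamma|=d(o,\gamma o)$. Let $\rho$ be a unitary representation of a subgroup $\Sigma\subset\Gamma$. Let $L^2(\Sigma,\rho)$ be the space of $\rho$-equivariant vector-valued functions on $\mathbb H$ that are square integrable modulo $\Sigma$. Let $\lambda_0(\Sigma,\rho)$ be the bottom of its Laplace spectrum. A *coefficient* of $\rho$ always means a function $\phi(\gamma)=\langle\rho(\gamma)u,u\rangle$.

Let $p_t$ be the heat kernel of $\mathbb H$. For a bounded function $\phi$ put
$$\Theta^\Sigma_\phi(t,x)=\sum_{\gamma\in\Sigma}p_t(x,\gamma x)\phi(\gamma).$$
By Gaussian decay and dominated convergence, this is jointly continuous in $x$ and in $\phi$, for bounded pointwise convergence.

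Suppose $\phi$ is the coefficient of $u$, and put $\Phi_t(y)=\sum_\gamma p_t(y,\gamma x)\rho(\gamma)u\in L^2(\Sigma,\rho)$. Unfolding gives
$$\langle f,\Phi_t\rangle=\langle (e^{-t\Delta}f)(x),u\rangle,\qquad e^{-t'\Delta}\Phi_t=\Phi_{t+t'},\qquad \Theta^\Sigma_\phi(t,x)=\|\Phi_{t/2}\|^2. \tag{1}$$
For $s>n/2$ we also have
$$\int_1^\infty e^{s(n-s)t}p_t(x,y)\,dt\asymp_s e^{-s\,d(x,y)}. \tag{2}$$
Indeed, the left side is positive and continuous. For $d(x,y)\ge1$, the integral over $(0,\infty)$ is the Green function, which is $\asymp e^{-s\,d(x,y)}$, and the integral over $(0,1)$ has Gaussian decay.

**Lemma 2.1.** *Let $n/2\le\vartheta\le n$. Let $\phi\ge0$ be a pointwise limit of coefficients of representations $\rho_i$ of $\Sigma$ with $\lambda_0(\Sigma,\rho_i)\ge\vartheta(n-\vartheta)$. Then $\sum_\Sigma\phi(\gamma)e^{-s|\gamma|}<\infty$ for all $s>\vartheta$.*

*Proof.* By (1), each of these coefficients satisfies
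$$\Theta^\Sigma(t,o)\le e^{-\vartheta(n-\vartheta)(t-1)}\,\Theta^\Sigma(1,o)\qquad(t\ge1).$$
Hence so does $\phi$. Multiply by $e^{s(n-s)t}$, integrate, and apply Tonelli's theorem and (2). ∎

### 2.3. Limit coefficients

A *limit coefficient* is a pointwise limit on $\Gamma$ of coefficients of unit vectors $u_i$ in pairwise inequivalent irreducible representations $\rho_i\in\hat K$.

**Proposition 2.2.** *Let $s>n/2$. Suppose that $\sum_\Lambda|\phi(\gamma)|e^{-s|\gamma|}<\infty$ for every limit coefficient $\phi$. Then $\sup_{\mathfrak a}N(s,\mathfrak a)<\infty$, and $N(s,\mathfrak a)=N(s,\mathcal O)$ for all $\mathfrak a$ coprime to some $\mathfrak a_0$.*

*Proof.* Put $\lambda=s(n-s)$. We first show that $\mathcal E=\{\rho\in\hat K:\lambda_0(\Lambda,\rho)\le\lambda\}$ is finite. Otherwise take distinct $\rho_i\in\mathcal E$ and unit eigenfunctions $f_i\in L^2(\Lambda,\rho_i)$ with eigenvalues at most $\lambda$.

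The scalar function $h_i(x)=\|f_i(x)\|$ on $\Lambda\backslash\mathbb H$ has norm $1$. Its Dirichlet energy is at most $\lambda$, since $|\nabla h_i|\le\|\nabla f_i\|$. So its projection to the span of the finitely many eigenfunctions below $n^2/4$ has squared norm at least $1-4\lambda/n^2>0$. Those eigenfunctions have arbitrarily small $L^2$ norm outside a large compact set. Hence there are $c>0$ and points $x_i$ in a fixed compact subset of $\mathbb H$ with $\|f_i(x_i)\|\ge c$.

Let $\phi_i$ be the coefficient of $f_i(x_i)/\|f_i(x_i)\|$. By (1) and Cauchy–Schwarz,
$$\Theta^\Lambda_{\phi_i}(t,x_i)\ge|\langle f_i,\Phi_{t/2}\rangle|^2\ge c^2e^{-\lambda t}.$$
Along a subsequence $x_i\to x$ and $\phi_i\to\phi$, and then $\Theta^\Lambda_\phi(t,x)\ge c^2e^{-\lambda t}$ for all $t$. By (2), $\sum_\Lambda|\phi(\gamma)|e^{-s|\gamma|}=\infty$, a contradiction.

Now $L^2(\Lambda(\mathfrak a)\backslash\mathbb H)=\bigoplus_\tau L^2(\Lambda,\tau)^{\oplus\dim\tau}$, where $\tau$ runs over the irreducible representations of $\Lambda/\Lambda(\mathfrak a)$. Each $\tau$ occurs in the restriction of an irreducible representation $\rho$ of $K/K(\mathfrak a)$. If $\tau$ contributes to $N(s,\mathfrak a)$, then $\rho\in\mathcal E$. So only finitely many $\tau$ ever contribute.

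Choose $\mathfrak a_0$ such that all members of $\mathcal E$ are trivial on $K(\mathfrak a_0)$. If $\mathfrak a$ is coprime to $\mathfrak a_0$, then $K(\mathfrak a)K(\mathfrak a_0)=K$, so only the trivial $\tau$ contributes. ∎

## 3. Theorem B and the lower bound

**Proof of Theorem B.** Fix $\vartheta$ with $\theta<\vartheta<n$. The set
$$\mathcal E_\Gamma=\{\rho\in\hat K:\lambda_0(\Gamma,\rho)\le\vartheta(n-\vartheta)\}$$
is finite, because each member contributes an eigenvalue at all sufficiently divisible levels. Its members are therefore trivial on some open normal subgroup $K'\subset K$. Let $\phi=\lim\phi_i$ be a limit coefficient, arising from $(\rho_i,u_i)$.

First, $\dim\rho_i\to\infty$. We use the standard argument from property (T). If not, then since $\Gamma$ is finitely generated, a subsequence converges pointwise as homomorphisms $\Gamma\to \mathrm U(D)$, for some $D$. For each $i$, only finitely many of the $\rho_i\otimes\bar\rho_j$ contain a member of $\mathcal E_\Gamma$; choose $j(i)>i$ outside these. The coefficients $D^{-1}\mathrm{tr}(\rho_i(\gamma)\rho_{j(i)}(\gamma)^{-1})$ of $\rho_i\otimes\bar\rho_{j(i)}$ tend to $1$. By Lemma 2.1 the lattice $\Gamma$ has critical exponent at most $\vartheta<n$, which is false.

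Next, $|\phi_i|^2$ is the coefficient of $u_i\otimes\bar u_i$. By Schur orthogonality, the $K'$-invariant component of this vector has squared norm
$$[K:K']\int_{K'}|\phi_i(k)|^2\,dk\le\frac{[K:K']}{\dim\rho_i}\longrightarrow0 .$$
The remaining component lies in a representation containing no member of $\mathcal E_\Gamma$. So Lemma 2.1 applies to $|\phi|^2$ on $\Gamma$. If $2s=s_1+s_2$ with $s_1>\delta$ and $s_2>\vartheta$, we obtain
$$\Big(\sum_{\Lambda}|\phi(\gamma)|e^{-s|\gamma|}\Big)^2\le\sum_{\Lambda}e^{-s_1|\gamma|}\cdot\sum_{\Gamma}|\phi(\gamma)|^2e^{-s_2|\gamma|}<\infty. \tag{3}$$
Proposition 2.2 now gives Theorem B and its Complement. ∎

**Proposition 3.1.** *If $\Lambda$ is Zariski dense, then $\delta_{\rm alg}(\Lambda)\le s_\infty(\Lambda)$.*

*Proof.* Let $H$ be a proper algebraic $F$-subgroup, and put $\Sigma=\Lambda\cap H(F)$ and $\Sigma_i=\Sigma\,\Lambda(i!)$. An integral polynomial vanishing on $H$ takes values divisible by $i!$ on $\Sigma_i$. So the groups $\Sigma_i$ decrease to $\Sigma$. As $\Sigma$ has infinite index, $[\Lambda:\Sigma_i]\to\infty$.

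Let $s_\infty(\Lambda)<s\le n$. Only finitely many irreducible congruence representations $\tau$ of $\Lambda$ have $\lambda_0(\Lambda,\tau)\le s(n-s)$, and they are all trivial on some $\Lambda(\mathfrak b)$.

The indicator $1_{\Sigma_i}$ is the coefficient of a basis vector of $\ell^2(\Lambda/\Sigma_i)$. The $\Lambda(\mathfrak b)$-invariant component of that vector has squared norm at most $[\Lambda:\Lambda(\mathfrak b)]/[\Lambda:\Sigma_i]$, which tends to $0$. Lemma 2.1, applied to $1_\Sigma$, shows that $\Sigma$ has critical exponent at most $s$. ∎

Applying this to $\Gamma$ and using [BC] recovers the classical bound $\delta_{\rm alg}(\Lambda)\le\delta_{\rm alg}(\Gamma)\le n-1$ for $n\ge3$. Only the first inequality of Theorem A remains to be proved. **From now on $n\ge5$, so $m\ge7$.**

## 4. Low eigenvalues of the lattice come from small representations

Call an irreducible representation of $K_{\mathfrak p}$ *small* if it has a nonzero vector fixed by the stabilizer in $K_{\mathfrak p}$ of some nonzero $x\in V_{\mathfrak p}$.

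Let $\mathcal S(V_{\mathfrak p})$ be the space of locally constant, compactly supported functions, with the linear action of $\mathrm O(V_{\mathfrak p})$. Every $K_{\mathfrak p}$-type of a subquotient of $\mathcal S(V_{\mathfrak p})$ is small. Indeed, it embeds in $\mathcal S(V_{\mathfrak p})$, and evaluation at a suitable $x\neq0$ is a nonzero functional on it that is invariant under the stabilizer of $x$.

**Proposition 4.1.** *If $\rho=\bigotimes\rho_{\mathfrak p}\in\hat K$ and $\lambda_0(\Gamma,\rho)<2(n-2)$, then every $\rho_{\mathfrak p}$ is small.*

### 4.1. Results used

Let $V'$ be a quadratic space over $F$ of dimension $m'\ge5$. Let $\sigma$ be an irreducible cuspidal representation of $\mathrm O(V')(\mathbb A)$, and let $\chi$ be a Hecke character of finite order.

In the orthogonal group of $V'\oplus(\text{hyperbolic plane})$, the stabilizer $P$ of an isotropic line has Levi factor $\mathrm{GL}_1\times \mathrm O(V')$. Let $J(z,\chi,\sigma)$ be the normalized induction of $\chi|\cdot|^z\otimes\sigma$ from $P$, and let $E(z,\chi,\sigma)$ be the associated family of Eisenstein series. Let $S$ be a sufficiently large finite set of places.

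**(F1)** [BC] The spectrum of a congruence quotient of $\mathbb H$ is contained in $\{j(n-j):0\le j<n/2\}\cup[(n^2-1)/4,\infty)$. For $n\ge5$, its part below $2(n-2)$ is therefore contained in $\{0,n-1\}$.

**(F2)** ([A, CZ, I]; for infinitesimal characters, [Sh].) There are self-dual unitary cuspidal representations $\tau_i$ of $\mathrm{GL}_{d_i}(\mathbb A)$ and integers $b_i\ge1$, with $\sum d_ib_i=2\lfloor m'/2\rfloor$, such that
$$\boxplus_i\ \boxplus_{j=0}^{b_i-1}\ \tau_i\,|\det|^{(b_i-1)/2-j}$$
matches $\sigma$ under the standard representation of the dual group. The matching holds for Satake parameters outside $S$ and for archimedean infinitesimal characters.

**(F3)** (Langlands; see [MW, II.1.7 and IV.3.12].) If $\chi^2\ne1$, then $E(z,\chi,\sigma)$ is holomorphic for $\mathrm{Re}\,z>0$. In general, its constant term is the sum of the section and its image under the intertwining operator $c^S(z,\chi)\bigotimes_{v\in S}M_v(z)$. Here
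$$c^S(z,\chi)=\frac{L^S(z,\sigma\times\chi)}{L^S(z+1,\sigma\times\chi)}\,a(z),$$
where $a(z)=1$ for $m'$ even and $a(z)=L^S(2z,\chi^2)/L^S(2z+1,\chi^2)$ for $m'$ odd. The unnormalized local operators $M_v(z)$ have no zeros, as one sees from sections supported in the open Bruhat cell.

**(F4)** (Mœglin [Mo] and Ginzburg–Jiang–Soudry [GJS]; see also [Wu, §§3–4].) Suppose that $\chi^2=1$ and that $E(z,\chi,\sigma)$ has a positive pole. Then its largest pole is $m'/2-j$ for an integer $j\ge0$. Moreover, for some automorphic sign character $\epsilon$, the representation $\sigma'=\sigma\otimes(\chi\circ\mathrm{sn})\otimes\epsilon$ has nonzero theta lift to $\mathrm{Mp}_{2j}$.

Statements (F2) and (F3) are usually given for $\mathrm{SO}$. They apply to $\mathrm O$ by restricting automorphic forms.

We use (F4) only in the following form:
$$E(z,\chi,\sigma)\text{ has a pole at }m'/2-1\ \Longrightarrow\ \text{each }\sigma'_{\mathfrak p}\text{ is a quotient of }\mathcal S(V'_{\mathfrak p}). \tag{4}$$
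Indeed, in this case $j\le1$. If $j=1$, the theta integral is a nonzero invariant pairing of $\sigma'$ with the Schrödinger model $\mathcal S(V'(\mathbb A))$. If $j=0$, then $\sigma'$ is trivial.

### 4.2. Proof of Proposition 4.1

By (F1), either $\rho$ is trivial and there is nothing to prove, or there is an eigenfunction $f\in L^2(\Gamma,\rho)$ with eigenvalue $n-1$. Put $\kappa=n/2-1\ge3/2$, so that $n-1=n^2/4-\kappa^2$.

Let $U$ be a sufficiently deep principal congruence subgroup of $\prod\mathrm O(L_{\mathfrak p})$. Then $\rho$ extends to $KU$ trivially on $U$, and $\mathrm O(V)(F)\cap KU=\Gamma$ by §2.1. Consider the functions
$$\gamma g_\infty k\longmapsto\langle\rho(k)u,f(g_\infty o)\rangle\qquad(\gamma\in \mathrm O(V)(F),\ k\in KU),$$
extended by zero. They embed $\rho$ in the space of square-integrable automorphic forms on $\mathrm O(V)$. So $\rho$ occurs in an irreducible cuspidal or residual representation $\pi$ whose component $\pi_{v_0}$ is spherical with parameter $\kappa$. It suffices to show that all $K_{\mathfrak p}$-types of $\pi_{\mathfrak p}$ are small. Note that the twisting characters in (F4) are trivial on $K$.

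**The cuspidal case.** Take $V'=V$ and $\sigma=\pi$. By (F2), the ratio of $L$-functions telescopes:
$$c^S(z,\chi)=a(z)\prod_i\frac{L^S\big(z-\frac{b_i-1}2,\ \tau_i\otimes\chi\big)}{L^S\big(z+\frac{b_i+1}2,\ \tau_i\otimes\chi\big)}. \tag{5}$$
By [JS], each $L^S(z,\tau_i\otimes\chi)$ is finite for $z>1$ and has no zero for $z\ge1$.

First let $\chi$ have order $3$; it is then trivial at the real places. The restricted roots of $\mathrm O(n+2,2)$ in the unipotent radical of $P$ are $e_1\pm e_2$, with multiplicity $1$, and $e_1$, with multiplicity $n$. By the Gindikin–Karpelevich formula, $M_{v_0}(z)$ acts on the spherical vector by a nonzero constant times
$$\frac{\Gamma(\frac{z-\kappa}2)}{\Gamma(\frac{z-\kappa+1}2)}\cdot\frac{\Gamma(\frac{z+\kappa}2)}{\Gamma(\frac{z+\kappa+1}2)}\cdot\frac{\Gamma(z)}{\Gamma(z+\frac n2)} .$$
This has a pole at $z=\kappa$, so (F3) forces $c^S(\kappa,\chi)=0$. By (5), some index, say $i=1$, has $\kappa-(b_1-1)/2<1$. That is, $b_1\ge n-2$.

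In the standard representation, the infinitesimal character of $\pi_{v_0}$ is the multiset
$$\{\kappa,-\kappa\}\cup\{\kappa,\kappa-1,\dots,-\kappa\},$$
with one extra $0$ if $n$ is even. It has $n-1$ distinct values, and $\kappa-1$ occurs exactly once.

The summand $(\tau_1,b_1)$ contributes $d_1$ strings of $b_1\ge n-2$ consecutive values, and each such string contains $\kappa-1$. Hence $d_1=1$, and $\tau_1$ is a character with $\tau_1^2=1$. Its string is symmetric about $0$, so $b_1=n-1$. All other $b_i$ are then at most $3$.

Now take $\chi=\tau_1$. The first numerator in (5) is $\zeta_F^S(z-\kappa)$, and all other factors are finite and nonzero at $z=\kappa+1$. So $E(z,\tau_1,\pi)$ has a pole at $\kappa+1=m/2-1$. By (4), all $K_{\mathfrak p}$-types of $\pi_{\mathfrak p}$ are small.

**The residual case.** Here $V=V'\oplus(\text{hyperbolic plane})$ with $V'$ anisotropic of dimension $n$. By the spectral decomposition in rank one, $\pi$ is a quotient of some $J(\kappa,\chi,\sigma)$ for which $E(z,\chi,\sigma)$ has a pole at $\kappa=m'/2-1$. By (F3), $\chi^2=1$.

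By (4), after twisting $\pi$ by $(\chi\circ\mathrm{sn})\epsilon$ we may assume that $\chi=1$ and that $\sigma_{\mathfrak p}$ is a quotient of $\mathcal S(V'_{\mathfrak p})$. Taking Hermitian duals, $\pi_{\mathfrak p}$ embeds in $J=J(-\kappa,1,\sigma)_{\mathfrak p}$. Let $e$ span the isotropic line fixed by $P$.

Suppose first that $\sigma_{\mathfrak p}$ is trivial on the spinor kernel of $\mathrm{SO}(V'_{\mathfrak p})$. Then evaluation of sections of $J$ at $g$ is invariant under the stabilizer of $g^{-1}e$ in $K_{\mathfrak p}$. So all $K_{\mathfrak p}$-types of $J$ are small.

Otherwise, the matrix coefficients of $\sigma_{\mathfrak p}$ vanish at infinity by the Howe–Moore theorem. Let $P'\subset \mathrm O(V'_{\mathfrak p})$ be the stabilizer of an isotropic line; its modulus character is $|\cdot|^{2\kappa}$. By Casselman's asymptotic formula, $|\cdot|^{-\kappa}$ is not a $\mathrm{GL}_1$-exponent of the normalized Jacquet module $r_{P'}(\sigma_{\mathfrak p})$.

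By the geometric lemma, $r_P(J)$ has a filtration with three pieces. Two are $|\cdot|^{\pm\kappa}\otimes\sigma_{\mathfrak p}$, and the third has the $\mathrm{GL}_1$-exponents of $r_{P'}(\sigma_{\mathfrak p})$. So $|\cdot|^{-\kappa}\otimes\sigma_{\mathfrak p}$ occurs exactly once. By Frobenius reciprocity, $\pi_{\mathfrak p}$ is the unique irreducible subrepresentation of $J$.

Finally, consider the map
$$\mathcal S(V_{\mathfrak p})\to\mathcal S(V'_{\mathfrak p}),\qquad \varphi\mapsto\Big(v\mapsto\int_{F_{\mathfrak p}}\varphi(ye+v)\,dy\Big).$$
It is surjective, $\mathrm O(V'_{\mathfrak p})$-equivariant, and invariant under the unipotent radical of $P$. It transforms under $\mathrm{GL}_1$ by $|\cdot|=|\cdot|^{n/2}|\cdot|^{-\kappa}$. Composing with the quotient map to $\sigma_{\mathfrak p}$ and using Frobenius reciprocity gives a nonzero map $\mathcal S(V_{\mathfrak p})\to J$. Its image contains $\pi_{\mathfrak p}$, which is therefore a subquotient of $\mathcal S(V_{\mathfrak p})$. ∎

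## 5. Small representations in a tensor square

Fix $\mathfrak p$, with uniformizer $\varpi$ and residue field $k$ of order $q$. Let $K_{\mathfrak p}(r)$ be the kernel of reduction modulo $\varpi^r$. For a vector $u$ in a unitary representation of a finite quotient of $K_{\mathfrak p}$, let
$$w(u)=\text{the squared norm of the projection of }u\otimes\bar u\text{ to the small isotypic components}.$$

Identify $\mathfrak g=\mathfrak{so}(V)$ with $\wedge^2V$ by $(a\wedge b)v=B(b,v)a-B(a,v)b$, and put $d=\dim\mathfrak g$.

Call $\mathfrak p$ *good* if $\mathfrak p\nmid6$ and $L_{\mathfrak p}$ is unimodular. In that case $K_{\mathfrak p}/K_{\mathfrak p}(1)$ is the quasisimple group $\Omega=\Omega(\bar V)$, where $\bar V=L/\mathfrak pL$.

### 5.1. Level one

Let $\mathfrak p$ be good. A *root line* is a line $\ell=\wedge^2\Pi\subset\mathfrak g(k)$, where $\Pi\subset\bar V$ is a totally isotropic plane. Then $1+\ell$ is a long root subgroup of $\Omega$. In any unitary representation of $\Omega$, let $P_\ell$ be the projection onto the vectors fixed by $1+\ell$.

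**Lemma 5.1.** *For a unit vector $u$ in a unitary representation of $\Omega$, we have $w(u)\le4\beta$, where $\beta=\max_\ell\|P_\ell u\|^2$ and $\ell$ runs over the root lines.*

*Proof.* A small representation of $\Omega$ embeds in the permutation representation $\mathbb C[\bar V]$. To see this, scale $x$ to be primitive in $L_{\mathfrak p}$. Since $\mathfrak g(k)\bar x=\bar x^\perp$, Hensel's lemma shows that the stabilizer of $x$ in $K_{\mathfrak p}$ maps onto the stabilizer of $\bar x$ in $\Omega$.

As $m\ge7$, we can choose a totally isotropic $3$-dimensional subspace $A\subset\bar V$ and a vector $e\in A^\perp$ with $c=B(e,e)\ne0$. For $x\in A$ and $y\in\wedge^2A$, put
$$h(x)=1+x\wedge e+\tfrac12(x\wedge e)^2,\qquad z(y)=1+y .$$
These generate a subgroup $\mathcal U\subset\Omega$ of order $q^6$. The $z(y)$ are central in $\mathcal U$, and
$$h(x)h(x')=h(x+x')\,z(-\tfrac c2\,x\wedge x').$$
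Fix a nontrivial character $\psi$ of $\wedge^3A\cong k$. For $\xi\in A$, the *$\xi$-eigenspace* of a representation is the subspace on which each $z(y)$ acts by $\psi(\xi\wedge y)$.

*Step 1: $h(k\xi)$ acts trivially on the $\xi$-eigenspace of $\mathbb C[\bar V]$.*

Let $\xi\neq0$, let $f$ lie in this eigenspace, and suppose $f(v)\ne0$. Put $A_v=A\cap v^\perp$. The group $z(\wedge^2A_v)$ fixes $v$, so $\xi\wedge(\wedge^2A_v)=0$. Hence $A_v$ is a plane containing $\xi$.

Choose $x'\in A$ with $B(x',v)=B(e,v)$. For $x\in k\xi$ we have
$$h(x)v=v+B(e,v)x=z(x\wedge x')v,$$
and $z(x\wedge x')$ fixes $f$. So $f(h(x)v)=f(v)$ on the support of $f$, and therefore everywhere.

*Step 2: coefficients of $\mathcal U$.*

Write $u=\sum_\xi u_\xi$ according to eigenspaces, and put $\nu(\xi)=\|u_\xi\|^2$. For each plane $\Pi\subset A$ we have $\nu(\Pi)=\|P_{\wedge^2\Pi}u\|^2\le\beta$.

Let $\xi\ne0$. The commutator pairing $\psi(-c\,\xi\wedge x\wedge x')$ on $A$ has radical $k\xi$. So every irreducible representation of $\mathcal U$ in the $\xi$-eigenspace has dimension $q$, and $h(k\xi)$ acts on it by scalars. Write $u_\xi=\sum_ju_{\xi,j}$ along an orthogonal decomposition into irreducibles, and put
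$$f_\xi(x)=\sum_j|\langle h(x)u_{\xi,j},u_{\xi,j}\rangle| .$$
This is a function on $A/k\xi$. It majorizes $|\langle h(x)u_\xi,u_\xi\rangle|$, and $f_\xi(0)=\nu(\xi)$. Schur orthogonality and Minkowski's inequality give $\sum_{A/k\xi}f_\xi^2\le q\,\nu(\xi)^2$.

If $\nu(\xi)\neq0$ and $\Pi\ni\xi$ is a plane, define
$$a_\xi(\Pi)=\frac1{q\,\nu(\xi)^2}\sum_{x\in\Pi/k\xi}f_\xi(x)^2 .$$
The $q+1$ lines of $A/k\xi$ meet only at $0$, so
$$\sum_{\Pi\ni\xi}a_\xi(\Pi)\le2. \tag{6}$$

*Step 3: the estimate.*

The vectors $u_\xi\otimes\bar u_{\xi'}$ lie in mutually orthogonal $\mathcal U$-invariant subspaces, and $u_\xi\otimes\bar u_{\xi'}$ lies in the $(\xi-\xi')$-eigenspace. By Step 1,
$$w(u)\le\sum_{\xi,\xi'}\ \mathop{\mathbb E}_{x\in k(\xi-\xi')}\ |\langle h(x)u_\xi,u_\xi\rangle|\,|\langle h(x)u_{\xi'},u_{\xi'}\rangle| .$$
Linearly dependent pairs contribute at most $2\beta$.

If $\xi,\xi'$ span a plane $\Pi$, then $k(\xi-\xi')$ maps bijectively onto both $\Pi/k\xi$ and $\Pi/k\xi'$. By Cauchy–Schwarz, the corresponding term is at most $\frac12\nu(\xi)\nu(\xi')\big(a_\xi(\Pi)+a_{\xi'}(\Pi)\big)$. By symmetry and (6), these terms total at most
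$$\sum_{\xi\ne0}\nu(\xi)\sum_{\Pi\ni\xi}a_\xi(\Pi)\,\nu(\Pi)\le2\beta .\qquad∎$$

**Lemma 5.2.** *In any unitary representation of $\Omega$:*

*(a) $\|[P_\ell,P_{\ell'}]\|\le2\,(4/(q-1))^{1/4}$ for all root lines $\ell,\ell'$.*

*(b) Suppose that there are no nonzero invariant vectors, that $q$ is large in terms of $m$, and that the root lines $\ell_1,\dots,\ell_d$ span $\mathfrak g(k)$. Then $\sum_j\|u-P_{\ell_j}u\|\ge1/4$ for every unit vector $u$.*

*Proof.* (a) Consider the pairing between the two isotropic planes. If it has rank at most $1$, the two root subgroups commute or generate a Heisenberg group over $k$. If it has rank $2$, they are opposite unipotent subgroups of a copy of $\mathrm{SL}_2(k)$. It suffices to treat irreducible representations of these groups. Write $P=P_\ell$ and $P'=P_{\ell'}$.

In the Heisenberg case, $P$ and $P'$ commute if the centre acts trivially. Otherwise the representation is the Schrödinger representation on $\ell^2(k)$. There $P$ and $P'$ project onto the constants and onto the delta function at $0$, so $\|PP'\|=q^{-1/2}$.

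In $\mathrm{SL}_2(k)$, an alternating product of four upper and lower unipotent matrices equals $1$ for exactly $2q-1$ of the $q^4$ choices. By the Plancherel formula,
$$\sum_\tau\dim\tau\cdot\mathrm{tr}_\tau(PP'PP')=|\mathrm{SL}_2(k)|\,\frac{2q-1}{q^4}\le2 .$$
Each trace is at least $\|PP'\|_\tau^4$, and a nontrivial $\tau$ has dimension at least $(q-1)/2$. Since $\|[P,P']\|\le2\|PP'\|$, this proves (a).

(b) Let $Y_j$ span $\ell_j$. The map $(a_j)\mapsto\prod_j(1+a_jY_j)$ on $k^d$ has degree at most $d$ and injective differential at $0$. Choose $d$ matrix entries whose Jacobian is nonzero at $0$. For large $q$, this Jacobian is nonzero at no fewer than $q^d/2$ points. By Bézout's theorem, each fibre contains at most $d^d$ such points. Since $|\Omega|\ll q^d$, the image has density $\gg_m1$ in $\Omega$.

If (b) failed, every $g$ in the image would satisfy $\|gu-u\|\le1/2$, and so $\mathbb E_{g\in\Omega}|\langle gu,u\rangle|^2\gg_m1$. But every nontrivial irreducible representation of $\Omega$ is nontrivial on the subgroup $\mathrm{SL}_2(k)$ above, so has dimension at least $(q-1)/2$. Schur orthogonality and Minkowski's inequality then bound this average by $2/(q-1)$, a contradiction. ∎

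### 5.2. Higher level

Let $\mathfrak g_{\mathfrak p}=\mathfrak{so}(V_{\mathfrak p})\cap\mathrm{End}(L_{\mathfrak p})$. The elements of its $\mathcal O_{\mathfrak p}$-dual $\mathfrak g_{\mathfrak p}^*$ are alternating forms on $V_{\mathfrak p}$. Let $\mathcal Z\subset\mathfrak g_{\mathfrak p}^*$ be the closed set of forms of rank at most $2$.

We consider two situations:

- $\mathfrak p$ is good, $r\ge2$ and $j=1$;
- $\mathfrak p$ is arbitrary, $r$ is large in terms of $\mathfrak p$, and $j=\lfloor r/3\rfloor$.

In both, the Cayley transform $C(Y)=(1+Y/2)(1-Y/2)^{-1}$ maps $\varpi^{r-j}\mathfrak g_{\mathfrak p}$ bijectively onto $K_{\mathfrak p}(r-j)$, and $C(Y)\equiv1+Y\bmod\varpi^r$ there. So $Y\mapsto C(\varpi^{r-j}Y)$ induces a $K_{\mathfrak p}$-equivariant isomorphism
$$\mathfrak g_{\mathfrak p}/\varpi^j\mathfrak g_{\mathfrak p}\cong K_{\mathfrak p}(r-j)/K_{\mathfrak p}(r).$$

Fix a character $\psi$ of $F_{\mathfrak p}$ with conductor $\mathcal O_{\mathfrak p}$. The characters of this group are $Y\mapsto\psi(\varpi^{-j}\eta(Y))$, for $\eta\in\mathfrak g^*_{\mathfrak p}/\varpi^j\mathfrak g^*_{\mathfrak p}$. We call those $\eta$ that occur in a representation of $K_{\mathfrak p}/K_{\mathfrak p}(r)$ its *weights*.

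**Lemma 5.3.** *Every weight of a small representation of $K_{\mathfrak p}/K_{\mathfrak p}(r)$ is the reduction of an element of $\mathcal Z$.*

*Proof.* Take a nonzero vector fixed by the stabilizer of $x\neq0$. Let $M=\mathfrak g_{\mathfrak p}\cap\wedge^2(x^\perp)$, which is a direct summand of $\mathfrak g_{\mathfrak p}$. The elements of $C(\varpi^{r-j}M)$ fix $x$, so some weight vanishes on $M$ modulo $\varpi^j$. That weight lifts to a form vanishing on $M$. The lift restricts to zero on the hyperplane $x^\perp$, so it has rank at most $2$. By Clifford's theorem all weights are $K_{\mathfrak p}$-conjugate. ∎

**Lemma 5.4.** *Let $k'$ be a finite field of odd order or a $p$-adic field. Let $\nu$ be a Borel probability measure on the alternating forms on $k'^m$ that gives mass at most $\beta$ to each linear hyperplane. Then*
$$(\nu\times\nu)\{(\eta,\eta'):\mathrm{rank}(\eta-\eta')\le2\}\le(4\beta)^{1/3}.$$

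*Proof.* By restricting forms to a $4$-dimensional subspace, we may assume $m=4$. The Pfaffian $\mathrm{Pf}$ is then a nondegenerate quadratic form in six variables that vanishes on forms of rank at most $2$.

Let $\eta,\eta_0,\eta_1,\eta_2$ be independent with law $\nu$. By Jensen's inequality, the cube of the left side is at most the probability that $\mathrm{Pf}(\eta-\eta_i)=0$ for $i=0,1,2$.

The $\eta_i$ are linearly dependent with probability at most $3\beta$. If they are linearly independent, subtracting the equations gives two independent affine equations for $\eta$. Some nontrivial combination of these is homogeneous, so they hold with conditional probability at most $\beta$. ∎

## 6. Proof of Theorem A

Let $\phi$ be a limit coefficient, arising from $(\rho_i,u_i)$. The *level* of $\rho_i$ at $\mathfrak p$ is the least $r\geq0$ such that $K_{\mathfrak p}(r)$ acts trivially. Since the $\rho_i$ are pairwise inequivalent, we may pass to a subsequence and choose primes $\mathfrak p_i$, with corresponding levels $r_i$, so that one of the following holds:

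- (I) the $\mathfrak p_i$ are good, their norms $q_i$ tend to infinity, and $r_i=1$;
- (II) the $\mathfrak p_i$ are good, $q_i\to\infty$, and $r_i\ge2$;
- (III) $\mathfrak p_i=\mathfrak p$ is fixed and $r_i\to\infty$.

Fix a nonprincipal ultrafilter $\omega$. Let $(\rho,\mathcal H)$ be the Hilbert space ultraproduct of the $\rho_i$, viewed as a representation of $\Gamma$. Then $\phi$ is the coefficient of $u=(u_i)$.

In cases (I) and (II), let $\mathbb K$ be the ultraproduct of the residue fields $k_i$. In case (III), let $\mathbb K=F_{\mathfrak p}$. In every case $\mathbb K$ contains $F$, and $\Gamma$ acts on $\mathfrak g_{\mathbb K}=\mathfrak g\otimes_F\mathbb K$ by the adjoint representation.

**Proposition 6.1.** *There are commuting orthogonal projections $P_\ell$ on $\mathcal H$, indexed by the lines $\ell\subset\mathfrak g_{\mathbb K}$, such that:*

*(a) $\rho(\gamma)P_\ell\,\rho(\gamma)^{-1}=P_{\gamma\ell}$ for all $\gamma\in\Gamma$;*

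*(b) $P_{\ell_1}\cdots P_{\ell_d}=0$ whenever $\ell_1,\dots,\ell_d$ span $\mathfrak g_{\mathbb K}$;*

*(c) if $v=(v_i)\in\mathcal H$ is killed by every $P_\ell$, then $\lim_\omega w(v_i)=0$, where $w$ is taken at $\mathfrak p_i$.*

*Proof.* In each case (a) is clear from the construction. In (c) we may assume that the $v_i$ are unit vectors.

*Case (I).* A line $\ell$ is an ultraproduct of lines $\ell_i\subset\mathfrak g(k_i)$. Put $P_\ell=(P_{\ell_i})$, with $P_{\ell_i}=0$ if $\ell_i$ is not a root line. Lemma 5.2 gives commutativity and (b). In (c), choose $\ell_i$ to maximize $\|P_{\ell_i}v_i\|$. These maxima tend to $0$ along $\omega$, so Lemma 5.1 applies.

*Case (II).* Identify $K_{\mathfrak p_i}(r_i-1)/K_{\mathfrak p_i}(r_i)$ with the abelian group $\mathfrak g(k_i)$. Let $P_{\ell_i}$ project onto the vectors fixed by $\ell_i$, and put $P_\ell=(P_{\ell_i})$. These projections commute. The normal subgroup $K_{\mathfrak p_i}(r_i-1)$ acts nontrivially in the irreducible representation $\rho_i$, so it fixes no nonzero vector. This gives (b).

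Let $\nu_i(\eta)$ be the squared norm of the component of $v_i$ of weight $\eta$. Then $\|P_{\ell_i}v_i\|^2$ is the $\nu_i$-mass of the hyperplane annihilating $\ell_i$. Under the hypothesis of (c), the largest such mass $\beta_i$ tends to $0$ along $\omega$. The weights of $v_i\otimes\bar v_i$ are distributed as $\eta-\eta'$ under $\nu_i\times\nu_i$. Lemmas 5.3 and 5.4 give $w(v_i)\le(4\beta_i)^{1/3}$.

*Case (III).* Put $j_i=\lfloor r_i/3\rfloor$. A locally constant function on $\mathfrak g^*_{\mathfrak p}$ is defined modulo $\varpi^{j_i}$ for large $i$. It therefore acts on the space of $\rho_i$ through the weight decomposition. This gives a $*$-representation of $C(\mathfrak g^*_{\mathfrak p})$ on $\mathcal H$, and hence a $\Gamma$-equivariant projection-valued Borel measure $\mathsf P$ on $\mathfrak g^*_{\mathfrak p}$. Put
$$P_\ell=\mathsf P(\{\eta:\eta(\ell)=0\}).$$
These projections commute. As $K_{\mathfrak p}(r_i-1)$ fixes no nonzero vector in $\rho_i$, we have $\mathsf P(\varpi\mathfrak g^*_{\mathfrak p})=0$. This gives (b).

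Under the hypothesis of (c), the measure $\nu=\|\mathsf P(\cdot)v\|^2$ vanishes on every linear hyperplane. For fixed $j$, its reduction modulo $\varpi^j$ is the $\omega$-limit of the reductions of the weight distributions of the $v_i$. So Lemma 5.3 gives
$$\lim_\omega w(v_i)\le(\nu\times\nu)\{\eta-\eta'\in\mathcal Z+\varpi^j\mathfrak g^*_{\mathfrak p}\}.$$
Let $j\to\infty$. Since $\mathcal Z$ is closed, the right side tends to $(\nu\times\nu)\{\eta-\eta'\in\mathcal Z\}$, which is $0$ by Lemma 5.4. ∎

**Decomposing $\mathcal H$.** The $P_\ell$ generate an abelian von Neumann algebra. For each nonzero subspace $W\subset\mathfrak g_{\mathbb K}$, define projections in this algebra by
$$P_W=\bigvee_{\ell_1+\dots+\ell_a=W}P_{\ell_1}\cdots P_{\ell_a},\qquad Q_W=P_W\Big(1-\bigvee_{W'\supsetneq W}P_{W'}\Big).$$
Clearly $P_WP_{W'}\le P_{W+W'}$. If $W\ne W'$, then $W+W'$ strictly contains one of them, so $Q_WQ_{W'}=0$. Downward induction on $\dim W$ gives $P_W\le\sum_{W'\supseteq W}Q_{W'}$. By (b), $Q_{\mathfrak g_{\mathbb K}}=0$. Therefore
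$$\mathcal H=\mathcal H_0\oplus\bigoplus_{0\ne W\subsetneq\mathfrak g_{\mathbb K}}Q_W\mathcal H ,$$
where $\mathcal H_0$ is $\Gamma$-invariant and is killed by every $P_\ell$, and where $\rho(\gamma)Q_W\mathcal H=Q_{\gamma W}\mathcal H$.

Write $u=v+v'$ with $v\in\mathcal H_0$ and $v'\perp\mathcal H_0$. Then $\phi=\phi_v+\phi_{v'}$, the sum of the coefficients of $v$ and $v'$. Put
$$s_*=\max\{\delta_{\rm alg}(\Lambda),\ (\delta+n-2)/2\}>n/2,$$
and let $s>s_*$.

**The coefficient $\phi_{v'}$.** We have
$$|\phi_{v'}(\gamma)|\le\sum_W\|Q_Wu\|\,\|Q_{\gamma W}u\| .$$
On $\Lambda$, the right side is a nonnegative coefficient of a direct sum of representations $\ell^2(\Lambda/\Lambda_W)$. Here $\Lambda_W$ is the stabilizer of a proper nonzero subspace $W$.

The adjoint representation is absolutely irreducible, so $\Lambda_W$ is not Zariski dense. Its critical exponent is thus at most $s_*$. The formula for the bottom of the spectrum, valid for every discrete group [Su], gives
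$$\lambda_0\big(\Lambda,\ell^2(\Lambda/\Lambda_W)\big)=\lambda_0(\Lambda_W\backslash\mathbb H)\ge s_*(n-s_*).$$
By Lemma 2.1, $\sum_\Lambda|\phi_{v'}(\gamma)|e^{-s|\gamma|}<\infty$.

**The coefficient $\phi_v$.** Write $v=(v_i)$. Remove from $v_i\otimes\bar v_i$ its small $K_{\mathfrak p_i}$-isotypic components. By Proposition 6.1(c), the coefficients of the remaining vectors still converge to $|\phi_v|^2$ along $\omega$. Since $\Gamma$ is countable, they also do so along a subsequence.

These vectors lie in representations of $K$ all of whose irreducible constituents have non-small $\mathfrak p_i$-component. By Proposition 4.1, such representations satisfy $\lambda_0(\Gamma,\cdot)\ge2(n-2)$. Lemma 2.1 with $\vartheta=n-2$ gives
$$\sum_\Gamma|\phi_v(\gamma)|^2e^{-s_2|\gamma|}<\infty\qquad(s_2>n-2).$$
Since $2s>\delta+n-2$, inequality (3) gives $\sum_\Lambda|\phi_v(\gamma)|e^{-s|\gamma|}<\infty$.

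Thus $\sum_\Lambda|\phi(\gamma)|e^{-s|\gamma|}<\infty$ for every limit coefficient $\phi$ and every $s>s_*$. Proposition 2.2 gives $s_\infty(\Lambda)\le s_*$ and the Complement. Together with §3, this proves Theorem A. ∎

## References

[A] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.

[AG+] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, Local intertwining relations and co-tempered A-packets of classical groups, arXiv:2410.13504.

[BB] V. Blomer, F. Brumley, On the Ramanujan conjecture over number fields, Ann. of Math. 174 (2011).

[BC] N. Bergeron, L. Clozel, Quelques conséquences des travaux d'Arthur pour le spectre et la topologie des variétés hyperboliques, Invent. Math. 192 (2013).

[BGS] J. Bourgain, A. Gamburd, P. Sarnak, Generalization of Selberg's 3/16 theorem and affine sieve, Acta Math. 207 (2011).

[BLS] M. Burger, J.-S. Li, P. Sarnak, Ramanujan duals and automorphic spectrum, Bull. AMS 26 (1992).

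[BMM] N. Bergeron, J. Millson, C. Mœglin, Hodge type theorems for arithmetic manifolds associated to orthogonal groups, IMRN (2017).

[BS] M. Burger, P. Sarnak, Ramanujan duals II, Invent. Math. 106 (1991).

[CHH] M. Cowling, U. Haagerup, R. Howe, Almost $L^2$ matrix coefficients, J. reine angew. Math. 387 (1988).

[CM] I. Calderón, M. Magee, Explicit spectral gap for Schottky subgroups of SL(2,ℤ), arXiv:2303.17950.

[CZ] R. Chen, J. Zou, Arthur's multiplicity formula for even orthogonal and unitary groups, arXiv:2103.07956.

[G] A. Gamburd, On the spectral gap for infinite index "congruence" subgroups of SL₂(ℤ), Israel J. Math. 127 (2002).

[GJS] D. Ginzburg, D. Jiang, D. Soudry, Poles of L-functions and theta liftings for orthogonal groups, J. Inst. Math. Jussieu 8 (2009).

[H] R. Howe, On a notion of rank for unitary representations of the classical groups, in *Harmonic analysis and group representations*, Liguori, 1982.

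[HD] Halleck-Dubé, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

[I] H. Ishimoto, The endoscopic classification of representations of non-quasi-split odd special orthogonal groups, arXiv:2301.12143.

[JS] H. Jacquet, J. Shalika, A non-vanishing theorem for zeta functions of GLₙ, Invent. Math. 38 (1976); On Euler products and the classification of automorphic representations I, Amer. J. Math. 103 (1981).

[Ki] H. Kim, P. Sarnak, Appendix 2 to H. Kim, Functoriality for the exterior square of GL₄ and the symmetric fourth of GL₂, J. AMS 16 (2003).

[KS] D. Kelmer, L. Silberman, A uniform spectral gap for congruence covers of a hyperbolic manifold, Amer. J. Math. 135 (2013).

[LP] P. Lax, R. Phillips, The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces, J. Funct. Anal. 46 (1982).

[LRS] W. Luo, Z. Rudnick, P. Sarnak, On Selberg's eigenvalue conjecture, GAFA 5 (1995).

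[Lu] C. Lutsko, Exceptional eigenvalue density for thin groups, arXiv:2608.18236.

[M] M. Magee, Quantitative spectral gap for thin groups of hyperbolic isometries, J. Eur. Math. Soc. 17 (2015).

[Mc] C. McMullen, Hausdorff dimension and conformal dynamics III, Amer. J. Math. 120 (1998).

[Mo] C. Mœglin, Non nullité de certains relèvements par séries thêta, J. Lie Theory 7 (1997).

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge, 1995.

[Sa] P. Sarkar, Generalization of Selberg's 3/16 theorem for geometrically finite thin subgroups of SO(n,1), arXiv:2606.18674; the convex cocompact case is arXiv:2006.07787.

[Sh] S. W. Shin, Weak transfer from classical groups to general linear groups, Essential Number Theory 3 (2024).

[Su] D. Sullivan, Related aspects of positivity in Riemannian geometry, J. Differential Geom. 25 (1987).

[SX] P. Sarnak, X. Xue, Bounds for multiplicities of automorphic representations, Duke Math. J. 64 (1991).

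[Wu] C. Wu, Theta correspondence and simple factors in global Arthur parameters, arXiv:2208.06566.
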